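\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\D}{\mathsf D}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ba}{{\boldsymbol a}}
\newcommand{\bb}{{\boldsymbol b}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\RT}{\mathcal{RT}}
\newcommand{\ND}{\mathcal N}
\newcommand{\TT}{\mathbb T}
\newcommand{\Nb}{\mathsf N}
\newcommand{\CTa}{\CT_{\ba}}
\newcommand{\oma}{\omega_{\ba}}
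\newcommand{\psa}{\psi_{\ba}}

\title[$p$-robust convergence of adaptive finite elements]{Polynomial-degree-robust saturation and convergence of adaptive finite elements in the de Rham complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider finite element approximations of the Poisson problem in two and three dimensions and of the curl--curl problem in three dimensions. We show that dividing the mesh size by a fixed factor reduces the error by a fixed factor, both independent of the polynomial degree $p$. We then prove that every adaptive loop with bulk marking and a $p$-robust estimator converges linearly, uniformly in $p$. It suffices that each marked element is bisected once or has its degree multiplied by a fixed number greater than one, and the choice between the two is arbitrary. Under mesh refinement, $p$-robust convergence was previously known only under a condition to be checked during the computation. As consequences, the standard $h$-adaptive method is optimal with constants independent of $p$, and a simple $hp$-method without coarsening converges at the rate $\exp(-bN^{1/3})$ in the number $N$ of unknowns for analytic data on polygons.
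\end{abstract}

\maketitle

\section{Introduction}

The convergence theory of adaptive finite element methods, which goes back to D\"orfler~\cite{Dor96}, is well developed when the polynomial degree $p$ is fixed. If $J_\ell$ denotes the squared energy error plus the squared data oscillation after $\ell$ steps, then
\begin{equation}\label{eq_intro_lin}
J_{\ell+n}\le C\gamma^nJ_\ell
\end{equation}
with $\gamma<1$, and the error decays at the best possible algebraic rate in the number of elements, see~\cite{BDD04,Ste07,CKNS08} and, for arbitrary bulk parameters, \cite{DS26}. The classical proofs use residual estimators and inverse inequalities, and their constants degenerate as $p$ grows.

Equilibrated fluxes remove the dependence on $p$ from the error estimator. The reason is that a minimization over piecewise polynomials of degree $p$ on a vertex patch is, up to a $p$-independent factor, as good as the minimization over the whole Sobolev space. This was proved in~\cite{BPS09} for triangles and in~\cite{EV20} for tetrahedra. Chaumont-Frelet and Vohral\'ik~\cite{CV} extended it to the entire de Rham complex and to general boundary patches. The error can thus be \emph{measured} uniformly in $p$. To show that it can also be \emph{reduced} uniformly in $p$, one needs a saturation inequality
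\begin{equation}\label{eq_intro_sat}
J(\text{refined space})\le\gamma\,J(\text{current space}),
\end{equation}
where neither $\gamma<1$ nor the amount of refinement depends on $p$.

For degree enrichment, \eqref{eq_intro_sat} was obtained with a $p$-dependent factor in~\cite{BPS13}. It was reduced to numerically tested inequalities in~\cite{CNSVb}, and Ding and Li~\cite{DL26} recently proved it for proportional enrichment on triangles. For mesh refinement, the question was left open by Daniel and Vohral\'ik~\cite{DV23} and by Chaumont-Frelet, Dong, Gantner, and Vohral\'ik~\cite{CDGV}. The latter work is the closest to ours. For the Poisson problem with piecewise polynomial source, it proves contraction and optimal rates with constants that are $p$-robust \emph{provided} that a computable quantity stays bounded. This holds after sufficiently many bisections, but their number was not known to be bounded in $p$. For the standard algorithm with one bisection per marked element, the convergence constants in~\cite[Appendix~B]{CDGV} depend on $p$.

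A related question is the exponential convergence of $hp$-adaptive methods. The a priori rate on polygons is $\exp(-bN^{1/3})$, see~\cite{GB86}. The adaptive theory of Canuto, Nochetto, Stevenson, and Verani~\cite{CNSVa} relies on a coarsening step, which most codes do not have. We know of no proof of this rate for an adaptive finite element method that only refines.

We address these questions as follows. For the Poisson and curl--curl problems, we prove (i) the saturation inequality~\eqref{eq_intro_sat} under mesh refinement, degree enrichment, or any mixture of the two; (ii) the linear convergence~\eqref{eq_intro_lin} of $h$- and $hp$-adaptive loops, whatever rule chooses between $h$ and $p$; and (iii) the optimality of the standard $h$-adaptive loop. All constants are independent of the degrees. For the Poisson problem, we deduce (iv) exponential convergence without coarsening.

The main idea is that a polynomial of degree $p$, viewed on subsimplices of relative size $t$, behaves on average like a polynomial of degree $p\sqrt t$. We apply this to the polynomial flux that represents the residual thanks to~\cite{CV}. A tensor-product construction on vertex patches then shows that such a residual is detected by test functions of degree $p$ on the finer mesh.

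Section~\ref{sec_setting} fixes the setting and Section~\ref{sec_main} states the main results. Exponential convergence is derived from them in Section~\ref{sec_exp}. Section~\ref{sec_prelim} gathers the tools, and Sections~\ref{sec_sat}--\ref{sec_opt} contain the three main proofs. Results quoted from the literature are called propositions.

\section{Setting}\label{sec_setting}

\subsection{Model problems}

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz polytope. We treat two cases together:
\begin{itemize}
\item $\D=\nabla$, $V=H^1_0(\Omega)$, $m=1$, and $d\in\{2,3\}$;
\item $\D=\curl$, $V=H_0(\curl,\Omega)$, $m=d=3$, and $\overline\Omega$ is homeomorphic to a ball.
\end{itemize}
In both cases $Z:=H^1_0(\Omega)^m\subset V$. We write $(\cdot,\cdot)_\omega$ and $\|\cdot\|_\omega$ for the $L^2(\omega)$ product and norm, and we omit $\omega=\Omega$. Let $g\in L^2(\Omega)^d$, and let $f\in L^2(\Omega)^m$ be orthogonal to the kernel of $\D$ in $V$. We seek $u\in V$ such that
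\begin{equation}\label{eq_pb}
(\D u,\D v)=(f,v)+(g,\D v)\qquad\forall v\in V.
\end{equation}
The field $\D u$ is unique. For $g=0$, these are the Poisson and curl--curl problems. For $f=0$, $u$ minimizes $\|\D v-g\|$, as in~\cite{CV}.

\subsection{Meshes and discrete spaces}

For a simplex $K$, let $h_K$ be its diameter and $\rho_K$ the diameter of its inscribed ball. We denote by $\CP_q(K)$ the polynomials of total degree at most $q$, and by $\Pi_q$ the $L^2$ projection onto them. We set $\RT_q=\CP_q^d+x\CP_q$ and $\ND_q=\CP_q^3+x\times\CP_q^3$. With a set of simplices as argument, these symbols denote broken spaces. Let $V_q(K)$ be $\CP_q(K)$ if $\D=\nabla$ and $\ND_q(K)$ if $\D=\curl$.

Fix $\kappa\ge1$. An \emph{$hp$-mesh} $\CH=(\CT,p)$ is a conforming simplicial mesh $\CT$ of $\Omega$ with degrees $p_K\ge1$ such that
\[
h_K\le\kappa\rho_K,\qquad p_K\le\kappa p_{K'}\ \text{ if }K\cap K'\neq\emptyset,\qquad g|_K\in\CP_{p_K+1}(K)^d .
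\]
We let $u_\CH$ be a Galerkin solution of~\eqref{eq_pb} in $V(\CH):=\{v\in V\mid v|_K\in V_{p_K}(K)\ \forall K\in\CT\}$. The total error is
\[
J(\CH):=\|\D(u-u_\CH)\|^2+\sum_{K\in\CT}\osc_K^2,\qquad
\osc_K:=\frac{h_K}{p_K}\|f-\Pi_{p_K-1}f\|_K .
\]
We write $\CH\le\CH'=(\CT',p')$ if each $K'\in\CT'$ lies in some $K\in\CT$ with $p_K\le p'_{K'}$. The spaces are then nested and the oscillation does not increase, so that
\begin{equation}\label{eq_pyth}
\|\D(u_{\CH'}-u_\CH)\|^2\le J(\CH)-J(\CH').
\end{equation}
We measure the local amount of refinement by
\begin{equation}\label{eq_t}
t(K'):=\frac{h_{K'}}{h_K}\Big(\frac{p_K}{p'_{K'}}\Big)^2\le1 .
\end{equation}

For a vertex $\ba$, $\CTa$ is the patch of elements containing $\ba$, $\oma$ is the corresponding open set, $h_\ba$ is its diameter, and $\psa$ is the hat function. For $\CA\subset\CT$, $\Nb(\CA)$ is the set of elements that meet an element of $\CA$, and $\Nb^k$ is the $k$-th iterate of $\Nb$.

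\subsection{Error estimators}

The residual is $R_\CH(v):=(\D(u-u_\CH),\D v)$. We set
\[
r_\ba:=\sup_{z\in H^1_0(\oma)^m,\ \|\nabla z\|=1}R_\CH(z),\qquad
\zeta_K^2:=\osc_K^2+\sum_{\ba\text{ vertex of }K}r_\ba^2 .
\]
For $\CA\subset\CT$ we write $\zeta(\CA)^2:=\sum_{K\in\CA}\zeta_K^2$, and likewise for $\osc$ and $\eta$.

\begin{definition}[Robust estimator]\label{def_est}
Indicators $\eta_K\ge0$ form a robust estimator if there is a constant $C_\eta$ such that, on all $hp$-meshes considered and for all elements $K$,
\[
\eta_K\le C_\eta\,\zeta(\Nb(K)),\qquad\zeta_K\le C_\eta\,\eta(\Nb(K)).
\]
\end{definition}

Lemma~\ref{lem_flux} gives a computable robust estimator for both problems. For the Poisson problem, it is the usual equilibrated flux estimator with the oscillation term $\osc_K$.

\subsection{Bisection}

For the adaptive methods, we fix an initial mesh $\CT_0$ satisfying the matching condition of~\cite[Section~4]{Ste08}. We denote by $\TT$ the set of its conforming refinements by newest-vertex bisection, and we use the following facts, see~\cite{BDD04,Ste08,CKNS08}. The descendants of $\CT_0$ have finitely many shapes up to translation and dilation, and those of generation $k$ have diameter comparable to $2^{-k/d}$. The coarsest common refinement $\CS\vee\CT$ of two meshes of $\TT$ belongs to $\TT$. Finally, if each $\CT_{j+1}$ is the coarsest refinement of $\CT_j$ in $\TT$ that contains no element of $\CM_j\subset\CT_j$, then
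\begin{equation}\label{eq_closure}
\#\CT_\ell-\#\CT_0\le C(\CT_0)\sum_{j<\ell}\#\CM_j .
\end{equation}
We take $\kappa$ large enough for all meshes of $\TT$.

The constants hidden in $\lesssim$ and $\approx$ depend only on $\kappa$ and, if $\D=\curl$, on $\Omega$. In statements about $\TT$ or about adaptive loops, they may also depend on $\CT_0$, on $C_\eta$, and on the parameters of the loop. They never depend on the degrees, on $f$, or on $g$.

\section{Main results}\label{sec_main}

Our first result is the saturation inequality~\eqref{eq_intro_sat}. It is proved in Section~\ref{sec_sat}.

\begin{theorem}[$p$-robust saturation]\label{thm_sat}
There are $t_0,\gamma_0\in(0,1)$, depending only on $\kappa$ and, if $\D=\curl$, on $\Omega$, such that
\[
J(\CH')\le\gamma_0J(\CH)
\]
for all $hp$-meshes $\CH\le\CH'$ with $t(K')\le t_0$ for all $K'\in\CT'$.
\end{theorem}

A local version follows at once. It shows that the criterion of~\cite{DV23,CDGV} holds, with a $p$-independent bound, after a $p$-independent number of bisections.

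\begin{corollary}[$p$-robust discrete efficiency]\label{cor_eff}
There is an integer $k_0$ depending only on $\CT_0$ with the following property. Let $\D=\nabla$ and $g=0$, let $\CH=(\CT,p)$ have uniform degree with $\CT\in\TT$, and let $f\in\CP_{p-1}(\CT)$. If $\CT'\in\TT$ refines $\CT$ by at least $k_0$ generations everywhere in $\oma$, then
\[
r_\ba\lesssim\max_{v\in\CP_p(\CT')\cap H^1_0(\oma),\ \|\nabla v\|\le1}R_\CH(v).
\]
\end{corollary}

\begin{proof}
Consider~\eqref{eq_pb} on the domain $\oma$ with the data $f$ and $-\nabla u_\CH$. Its solution is the Riesz representative of $R_\CH$ in $H^1_0(\oma)$. Its Galerkin solution on $(\CTa,p)$ is zero, so the total error there is $r_\ba^2$. On the refined patch, the total error is $r_\ba^2-M^2$, where $M$ is the above maximum. For $k_0$ large enough, Theorem~\ref{thm_sat} gives $(1-\gamma_0)r_\ba^2\le M^2$.
\end{proof}

The next theorem is our principal result. It shows that an adaptive loop needs neither deep refinement nor any knowledge of $t_0$. The proof is given in Section~\ref{sec_lin}. We abbreviate $J_\ell:=J(\CH_\ell)$.

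\begin{theorem}[$p$-robust linear convergence]\label{thm_lin}
Let $\eta$ be a robust estimator, $0<\theta\le1$, and $\Lambda>1$. Let $\CH_0\le\CH_1\le\dots$ be $hp$-meshes $\CH_\ell=(\CT_\ell,p^\ell)$ with $\CT_\ell\in\TT$. Assume that for each $\ell$ there is a set $\CM_\ell\subset\CT_\ell$ with
\begin{equation}\label{eq_bulk}
\eta_\ell(\CM_\ell)^2\ge\theta\,\eta_\ell(\CT_\ell)^2
\end{equation}
such that every $K\in\CM_\ell$ satisfies either $K\notin\CT_{\ell+1}$ or $p^{\ell+1}_K\ge\Lambda p^\ell_K$. Then
\[
J_{\ell+n}\le C\gamma^nJ_\ell\qquad\forall\ell,n\ge0,
\]
where $C$ and $\gamma<1$ depend only on $\CT_0$, $\kappa$, $C_\eta$, $\theta$, and $\Lambda$.
\end{theorem}

To bound the number of elements, we specialize to the \emph{standard loop}. Here the degree $p_\ell$ is the same on all elements and is nondecreasing in $\ell$. The set $\CM_\ell$ has minimal cardinality subject to~\eqref{eq_bulk}, and $\CT_{\ell+1}$ is the coarsest refinement of $\CT_\ell$ in $\TT$ that contains no element of $\CM_\ell$. For constant $p_\ell$, this is the usual $h$-adaptive method. The following result is proved in Section~\ref{sec_opt}.

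\begin{theorem}[$p$-robust optimality]\label{thm_opt}
There is $\theta_\star>0$, depending only on $\CT_0$ and $C_\eta$, such that the following holds for the standard loop with $0<\theta\le\theta_\star$. If $p_j=p$ for $k\le j\le\ell$, and if $\CS\in\TT$ satisfies $J(\CS,p)\le cJ_\ell$, then
\[
\sum_{j=k}^\ell\#\CM_j\le C(\#\CS-\#\CT_0).
\]
In particular, if $k=0$, then $\#\CT_{\ell+1}-\#\CT_0\le C(\#\CS-\#\CT_0)$. The constants $c,C>0$ depend only on $\CT_0$, $C_\eta$, and $\theta$.
\end{theorem}

\begin{remark}[Algebraic rates]
For constant degree, Theorem~\ref{thm_opt} says that $J_\ell\le c^{-1}J(\CS,p)$ for every $\CS\in\TT$ with $C(\#\CS-\#\CT_0)<\#\CT_\ell-\#\CT_0$. Hence every algebraic rate that is possible in $\TT$ is attained, with a constant independent of $p$.
\end{remark}

\begin{remark}[Constrained minimization]
For $f=0$, $J(\CH)$ is the difference between the squares of the discrete and continuous minima of $\|\D v-g\|$. If $\overline\Omega$ is a ball topologically, the constrained minimizations of~\cite{CV} in $H_0(\curl,\Omega)$ and $H_0(\ddiv,\Omega)$ take this form after subtracting one admissible discrete field. Iterating Theorem~\ref{thm_sat} shows that, under uniform bisection, their stability constants tend to one geometrically, uniformly in $p\ge1$.
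\end{remark}

\begin{remark}[Scope]
We do not compute $k_0$ or $\theta_\star$. In particular, we do not claim that the few bisections used in the experiments of~\cite{CDGV} suffice in Corollary~\ref{cor_eff}. Discrete problems are solved exactly, and we count unknowns rather than operations.
\end{remark}

\section{Exponential convergence without coarsening}\label{sec_exp}

Since the constants above do not depend on the degree, we may let the degree grow with the mesh. In this section $g=0$. Fix $\alpha>0$ and run the standard loop with $\theta\le\theta_\star$ and
\begin{equation}\label{eq_schedule}
p_\ell:=\text{the largest power of two not exceeding }(\#\CT_\ell/\#\CT_0)^\alpha .
\end{equation}
The spaces are nested, and no smoothness indicator is used. Their dimensions satisfy
\begin{equation}\label{eq_dim}
N_\ell:=\dim V(\CH_\ell)\lesssim(\#\CT_\ell)^{1+\alpha d}.
\end{equation}

\begin{corollary}[Comparison with all meshes and degrees]\label{cor_hp}
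If $\CS\in\TT$ and $q\ge1$ satisfy $J(\CS,q)\le cJ_\ell$, then $\#\CT_{\ell+1}\lesssim\#\CS+q^{1/\alpha}$.
\end{corollary}

\begin{proof}
Set $x:=\#\CS+q^{1/\alpha}$. The steps $j\le\ell$ with $p_j<x^\alpha$ come first and have $\#\CT_j\lesssim x$. Since marked elements are bisected, these steps mark $\lesssim x$ elements in total. The remaining steps form at most $1+\alpha\log_2^+(\#\CT_\ell/x)$ blocks of constant degree $p\ge q$. For each such step $j$, we have $J(\CS,p)\le J(\CS,q)\le cJ_j$. By Theorem~\ref{thm_opt}, each block marks $\lesssim x$ elements. By~\eqref{eq_closure}, the ratio $y:=\#\CT_{\ell+1}/x$ satisfies $y\lesssim1+\log_2^+y$, so $y\lesssim1$.
\end{proof}

For instance, let $\alpha=1/d$, and consider any mesh of $\TT$ with arbitrary degrees and $\sum_Kp_K^d=N$. Taking $q=\max_Kp_K$, we see that the loop reaches its total error, up to the factor $c^{-1}$, with $\lesssim N^2$ unknowns. The loop therefore converges exponentially in a power of $N_\ell$ whenever some sequence of such spaces does. For $\alpha=1$, we recover the a priori rates of~\cite{GB86,FS20}.

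\begin{corollary}[Exponential convergence]\label{cor_exp}
Let $\D=\nabla$ and $\alpha=1$. Assume that there are a set $\mathcal C$ of vertices of $\CT_0$, $A>0$, and $\beta\in(0,1)$ such that
\begin{equation}\label{eq_analytic}
|\partial^\nu u(x)|\le A^{|\nu|}|\nu|!\operatorname{dist}(x,\mathcal C)^{\beta-|\nu|}\qquad\forall x\in\Omega,\ |\nu|\ge1 .
\end{equation}
Then there are $C,b>0$, independent of $\ell$, such that
\[
\|\nabla(u-u_{\CH_\ell})\|\le C\exp\big(-bN_\ell^{1/(d+1)}\big).
\]
\end{corollary}

Assumption~\eqref{eq_analytic} holds on every polygon if $f$ is analytic on $\overline\Omega$, see~\cite{BG88}. For $d=3$, it allows point singularities but not edge singularities.

\begin{proof}
In this proof, constants may depend on $u$. Let $\CS_n$ result from $\CT_0$ by marking, $n$ times in succession, the elements that meet $\mathcal C$. By~\eqref{eq_closure}, $\#\CS_n\lesssim n$. We bound the local errors $e(K)$ of~\eqref{eq_e} on $\CS_n$ for the degree $n$.

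If $K$ meets $\mathcal C$, then $h_K\lesssim2^{-n/d}$ and $e(K)\le\|\nabla u\|_K^2+h_K^2\|f\|^2\lesssim h_K^{2\beta}$. Otherwise $\operatorname{dist}(K,\mathcal C)\gtrsim h_K$. After scaling $K$ to unit size and subtracting a constant, $u$ then extends to a bounded holomorphic function on a complex neighborhood of $K$, with uniform bound and width. The Bernstein--Walsh theorem gives $v\in\CP_n(K)$ with $h_K|\nabla(u-v)|+h_K^2|\Delta(u-v)|\lesssim e^{-b_1n}$ on $K$, so that $e(K)\lesssim e^{-2b_1n}$. By Lemma~\ref{lem_mark}, $J(\CS_n,n)\lesssim e^{-b_2n}$.

Let $n=\lfloor\epsilon\#\CT_\ell\rfloor$, which we may assume positive by enlarging $C$. For a small fixed $\epsilon$, the conclusion of Corollary~\ref{cor_hp} fails for $(\CS_n,n)$. Hence $J_\ell<c^{-1}J(\CS_n,n)\lesssim e^{-b_2n}$, and we conclude by~\eqref{eq_dim}.
\end{proof}

\section{Preliminary results for the proofs}\label{sec_prelim}

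\subsection{Stable minimization and regular potentials}

For $d=3$, the following result is proved in~\cite[Proposition~3.1 and Corollary~3.4]{CV}, which builds on~\cite{EV20}. For $d=2$, see~\cite{BPS09,EV15}. Derivatives of broken polynomials are taken elementwise.

\begin{proposition}[Stable minimization on vertex patches]\label{prop_min}
Let $\ba$ be a vertex and $q\ge1$.

\textup{(i)} For $w\in\CP_q(\CTa)$ and $v\in H^1_0(\oma)$, there is $s\in\CP_q(\CTa)\cap H^1_0(\oma)$ with
\[
\|\nabla(s-w)\|_{\oma}\lesssim\|\nabla(v-w)\|_{\oma}.
\]

\textup{(ii)} Let $\Gamma$ be either $\partial\oma$ or the union of the faces opposite to $\ba$, and let $H_{0,\Gamma}(\ddiv,\oma)$ denote the fields with zero normal trace on $\Gamma$. For $w\in\RT_q(\CTa)$ and $v\in H_{0,\Gamma}(\ddiv,\oma)$ with $\ddiv v\in\CP_q(\CTa)$, there is $s\in\RT_q(\CTa)\cap H_{0,\Gamma}(\ddiv,\oma)$ with
\[
\ddiv s=\ddiv v,\qquad\|s-w\|_{\oma}\lesssim\|v-w\|_{\oma}.
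\]
\end{proposition}

\begin{proposition}[Regular potentials, \cite{CM10}]\label{prop_pot}
Let $\omega\subset\mathbb R^3$ be a Lipschitz polyhedron whose closure is homeomorphic to a ball. Every divergence-free $y\in H_0(\ddiv,\omega)$ equals $\curl z$ for some $z\in H^1_0(\omega)^3$ with $\|\nabla z\|_\omega\le C(\omega)\|y\|_\omega$.
\end{proposition}

In both of our cases, it follows that
\begin{equation}\label{eq_dual}
\|\D(u-u_\CH)\|\lesssim\sup_{z\in Z,\ \|\nabla z\|=1}R_\CH(z).
\end{equation}

\subsection{The Legendre seminorm of a simplex}

Let $K$ have vertices $\ba_i$ and barycentric coordinates $\lambda_i$. For $x\in K$ and $\xi\in\mathbb R^d$, we set
\[
A_K(x;\xi):=\sum_{i<j}\lambda_i(x)\lambda_j(x)\big((\ba_i-\ba_j)\cdot\xi\big)^2=\sum_i\lambda_i(x)\big((\ba_i-x)\cdot\xi\big)^2 .
\]
This is the variance of $y\mapsto\xi\cdot y$ for the probability measure $\sum_i\lambda_i(x)\delta_{\ba_i}$, whose mean is $x$. We define $[v]_K^2:=\int_KA_K(x;\nabla v)\,dx$, summing over components for vectors and matrices. The operator associated with this quadratic form has the eigenvalue $n(n+d)$ on the $L^2(K)$-orthogonal polynomials of degree $n$, see~\cite{BS00}. Together with the standard inverse inequalities~\cite{Sch98}, this gives, for $q\ge1$,
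\begin{align}
\|v-\Pi_{q-1}v\|_K&\le q^{-1}[v]_K\le\frac{h_K}q\|\nabla v\|_K&&\forall v\in H^1(K),\label{eq_jackson}\\
\frac1q[v]_K+\frac{h_K}{q^2}\|\nabla v\|_K+\frac{h_K^{1/2}}q\|v\|_{\partial K}&\lesssim\|v\|_K&&\forall v\in\CP_q(K).\label{eq_inverse}
\end{align}
The next inequality converts mesh refinement into a gain in degree.

\begin{lemma}[Subsimplices]\label{lem_sub}
For every simplex $K'\subset K$, all $x\in K'$, and all $\xi\in\mathbb R^d$,
\[
A_{K'}(x;\xi)\le(d+1)\frac{h_{K'}}{\rho_K}A_K(x;\xi).
\]
\end{lemma}

\begin{proof}
Let $\mathbb E$ and $\operatorname{Var}$ refer to the probability measure on the vertices of $K'$ with mean $x$. Set $s:=h_{K'}/\rho_K$ and $m_i:=\min_{K'}\lambda_i\ge0$. Since $|\nabla\lambda_i|\le1/\rho_K$, we have $0\le\lambda_i-m_i\le s$ on $K'$. Hence
\[
\operatorname{Var}\lambda_i\le\mathbb E(\lambda_i-m_i)^2\le s\,\mathbb E\lambda_i=s\lambda_i(x).
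\]
Now $\xi\cdot(y-x)=\sum_i((\ba_i-x)\cdot\xi)\lambda_i(y)$ for all $y$. Since $\operatorname{Var}^{1/2}$ is a seminorm,
\[
A_{K'}(x;\xi)^{1/2}\le\sum_i|(\ba_i-x)\cdot\xi|\,(s\lambda_i(x))^{1/2}\le\big((d+1)sA_K(x;\xi)\big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Polynomial representation of the residual}

We apply the flux equilibration of~\cite{BPS09,EV15} to each component of the residual. Divergence-constrained patch problems were used for the curl--curl problem in a related way in~\cite{CF23}.

\begin{lemma}[Equilibration]\label{lem_flux}
For every $hp$-mesh $\CH$, there are an $m\times d$ matrix field $\tau$ and $\varphi\in L^2(\Omega)^m$ such that
\begin{equation}\label{eq_rep}
R_\CH(z)=(\varphi,z)-(\tau,\nabla z)\qquad\forall z\in Z .
\end{equation}
On each $K\in\CT$, $\tau$ is a polynomial of degree $\lesssim p_K$, and $(h_K/p_K)\|\varphi\|_K\lesssim\osc_K$. The indicators $\eta_K:=\|\tau\|_K+\osc_K$ form a robust estimator, and
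\begin{equation}\label{eq_equiv}
\|\tau\|^2\lesssim J(\CH)\approx\zeta(\CT)^2 .
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq_pb}, $R_\CH(z)=(f,z)-(G,\nabla z)$, where the entries of $G$ are fixed linear combinations of the components of $\D u_\CH-g$. Let $q_\ba:=2+\max_{K\in\CTa}p_K$; if $\D=\nabla$ and $g=0$, the term $2$ can be dropped. Let $\Gamma$ be the union of the faces opposite to $\ba$. For each row $G_i$, let $\sigma_{\ba,i}$ minimize $\|\psa G_i+\sigma\|_{\oma}$ over all $\sigma\in\RT_{q_\ba}(\CTa)\cap H_{0,\Gamma}(\ddiv,\oma)$ with
\[
\ddiv\sigma=\Pi_{q_\ba}(\psa f_i)-\nabla\psa\cdot G_i .
\]
At an interior vertex, the right-hand side has the integral $R_\CH(\psa e_i)=0$, as required. We set
\[
\tau_i:=\sum_\ba(\psa G_i+\sigma_{\ba,i}),\qquad
\varphi_{\ba,i}:=(I-\Pi_{q_\ba})(\psa f_i),\qquad
\varphi_i:=\sum_\ba\varphi_{\ba,i}.
\]
Integration by parts gives~\eqref{eq_rep}. On $K$, the function $\varphi_{\ba,i}$ is orthogonal to $\CP_{p_K}(K)$, and its norm is at most $\|f-\Pi_{p_K-1}f\|_K$.

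By duality, the minimum over the whole space $H_{0,\Gamma}(\ddiv,\oma)$, under the same constraint, is the supremum of $R_\CH(\psa ve_i)-(\varphi_{\ba,i},v)$. Here $v\in H^1(\oma)$ satisfies $\|\nabla v\|_{\oma}=1$, and it has zero mean if $\ba$ is interior and vanishes on $\partial\oma\setminus\Gamma$ otherwise. By the Poincar\'e--Friedrichs inequality and~\eqref{eq_jackson}, this supremum is $\lesssim r_\ba+\osc(\CTa)$. Proposition~\ref{prop_min}(ii) thus gives $\|\tau\|_K\lesssim\zeta(\Nb(K))$.

Conversely, \eqref{eq_rep} and~\eqref{eq_jackson} give $|R_\CH(z)|\lesssim\sum_K\eta_K\|\nabla z\|_K$. Hence $r_\ba\lesssim\eta(\CTa)$ and, by~\eqref{eq_dual}, $J(\CH)\lesssim\eta(\CT)^2$. Finally, $r_\ba\lesssim\|\D(u-u_\CH)\|_{\oma}$ yields $\zeta(\CT)^2\lesssim J(\CH)$.
\end{proof}

\section{Proof of Theorem~\ref{thm_sat}}\label{sec_sat}

We first approximate a test function by a piecewise polynomial so that the gradient of the error is bounded and is almost orthogonal to fields with a small Legendre seminorm. We then use this approximation to estimate the residual after refinement.

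\subsection{A one-dimensional operator}

The following operator is a mean of de la Vall\'ee Poussin type. Averaged Legendre projections also serve to preserve edge moments in~\cite{DL26}.

\begin{lemma}[Averaged projection]\label{lem_1d}
For $n\ge1$ and $v\in H^1(0,1)$, define $Qv\in\CP_{2n}(0,1)$ by
\[
(Qv)(0)=v(0),\qquad(Qv)'=\widetilde Qv',\qquad\widetilde Q:=\frac1n\sum_{k=n+1}^{2n}\Pi_{k-1}.
\]
Then $\widetilde Q$ is an $L^2$ contraction, $\Pi_{n-1}Q=\Pi_{n-1}$, $\Pi_{n-1}\widetilde Q=\Pi_{n-1}$, and
\[
\|Qv\|_{(0,1)}\le\|v\|_{(0,1)}+Cn^{-2}\|v'\|_{(0,1)}.
\]
\end{lemma}

\begin{proof}
The claims on $\widetilde Q$ are clear. We map to $(-1,1)$ and expand $v'=\sum_j(2j+1)c_jL_j$ in Legendre polynomials, so that $\|v'\|^2=2\sum_j(2j+1)c_j^2$. Let $Q_kv$ be the primitive of $\Pi_{k-1}v'$ that agrees with $v$ at the left endpoint. Then $Q$ is the mean of $Q_{n+1},\dots,Q_{2n}$, and
\[
v-Q_kv=\sum_{j\ge k}c_j(L_{j+1}-L_{j-1}).
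\]
For $k>n$, this is orthogonal to $\CP_{n-1}$. Applying $\Pi_k$, we find $Q_kv=\Pi_kv+c_kL_{k-1}+c_{k+1}L_k$. By orthogonality,
\[
\Big\|\frac1n\sum_{k=n+1}^{2n}c_kL_{k-1}\Big\|^2=\frac1{n^2}\sum_{k=n+1}^{2n}\frac{2c_k^2}{2k-1}\lesssim n^{-4}\|v'\|^2 .
\]
The same bound holds for the mean of the $c_{k+1}L_k$. The mean of the $\Pi_kv$ has norm at most $\|v\|$.
\end{proof}

\subsection{Approximation of test functions on a vertex patch}

\begin{lemma}[Weak approximation of gradients]\label{lem_fortin}
Let $\ba$ be a vertex of a mesh $\CT$, $q\ge1$, and $v\in H^1_0(\Omega)$. There is $w\in\CP_q(\CTa)\cap H^1_0(\oma)$ such that $y:=\psa v-w$ satisfies
\begin{equation}\label{eq_F1}
\|\nabla y\|_{\oma}+\frac q{h_\ba}\|y\|_{\oma}\lesssim\|\nabla v\|_{\oma}
\end{equation}
and, for all $K\in\CTa$, $\tau\in H^1(K)^d$, and $0<\delta\le1$,
\begin{equation}\label{eq_F2}
|(\tau,\nabla y)_K|\lesssim\Big(\delta\|\tau\|_K+\frac{\|\tau\|_K+[\tau]_K}{\delta q}\Big)\|\nabla v\|_{\oma}.
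\end{equation}
\end{lemma}

\begin{proof}
By scaling, we assume that $h_\ba=1$, and we set $M:=\|\nabla v\|_{\oma}$. If $q\le2d$, we take $w=c\psa$, where $c$ is the mean of $v$ on $\oma$ for an interior vertex and $c=0$ otherwise. Both claims then follow from the Poincar\'e--Friedrichs inequality. From now on, $n:=\lfloor(q-1)/(2d)\rfloor\ge1$, so that $n\approx q$.

{\bf Step 1: extension to a union of cubes.}
On $K\in\CTa$, we use as coordinates $x_1,\dots,x_d$ the hat functions of the vertices $\bb_1,\dots,\bb_d$ of $K$ other than $\ba$. They identify $K$ with the subset $\{|x|_1\le1\}$ of a cube $C_K=[0,1]^d$. In these coordinates, $\psa=1-|x|_1$ and $\partial_j=(\bb_j-\ba)\cdot\nabla$. We regard all the $C_K$ as coordinate cubes of one Euclidean space, which has one axis for each vertex $\bb\ne\ba$ of the patch. A face of $K$ containing $\ba$ corresponds to a facet $\{x_j=0\}$ of $C_K$. This facet is shared with another cube if the face is interior. Otherwise, we call it a Dirichlet facet.

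We extend $v$ to $C_K$ by $v(x):=v(x/|x|_1^2)$ for $|x|_1>1$. This change of variables is bilipschitz, fixes $\{|x|_1=1\}$, and acts on a shared facet in the same way from both sides. Hence $\|\nabla v\|_{C_K}\lesssim M$, the traces of $v$ match on shared facets, and they vanish on Dirichlet facets.

{\bf Step 2: smoothing at the scale $n^{-2}$.}
Divide each cube into equal cubic cells of side $n^{-2}$. Let $\tilde v$ be the continuous, cellwise multilinear function with the following nodal values: zero at nodes on a Dirichlet facet, and the mean of $v$ over one adjacent cell at all other nodes.

Since $\Omega$ is Lipschitz, the elements containing a given subsimplex of the mesh are connected through faces containing that subsimplex. Therefore the boundedly many cells around a node are connected through common facets. The means of $v$ over two cells with a common facet differ by at most $Cn^{d-2}$ times the $L^2$ norm of $\nabla v$ on these cells. The same bound holds for the mean over a cell with a facet on which $v$ vanishes. The Poincar\'e and trace inequalities on the cells then give the usual Cl\'ement estimates
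\begin{equation}\label{eq_clement}
\|\nabla\tilde v\|_{C_K}+n\|v-\tilde v\|_{\partial C_K}+n^2\|v-\tilde v\|_{C_K}\lesssim M .
\end{equation}

{\bf Step 3: polynomial approximation.}
On each cube, let $v_n:=(Q\otimes\dots\otimes Q)\tilde v$, with $Q$ from Lemma~\ref{lem_1d}. Its total degree is at most $2dn\le q-1$. Since $Q$ preserves the value at $0$, the trace of $v_n$ on $\{x_j=0\}$ is obtained by applying $Q$ in the other variables to the trace of $\tilde v$. Thus these traces match on shared facets and vanish on Dirichlet facets. Consequently, $w:=\psa v_n$ belongs to $\CP_q(\CTa)\cap H^1_0(\oma)$.

Continuous piecewise affine functions $\phi$ on the grid of step $n^{-2}$ satisfy $\|\phi'\|\lesssim n^2\|\phi\|$. By Lemma~\ref{lem_1d}, $Q$ is therefore uniformly $L^2$-bounded on them. Now $\partial_jv_n$ is obtained from $\partial_j\tilde v$ by applying $\widetilde Q$ in $x_j$ and $Q$ in the other variables. Hence $\|\nabla v_n\|_{C_K}\lesssim M$. Moreover, if $P_k$ denotes the $L^2(C_K)$ projection onto polynomials of degree less than $k$ in each variable, then
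\begin{equation}\label{eq_moments}
P_n(\tilde v-v_n)=0,\qquad P_n\partial_j(\tilde v-v_n)=0\quad(1\le j\le d).
\end{equation}
The tensor Legendre expansion gives
\begin{equation}\label{eq_cube}
\|\chi-P_k\chi\|_{C_K}^2\le k^{-2}\sum_j\int_{C_K}x_j(1-x_j)|\partial_j\chi|^2\qquad\forall\chi\in H^1(C_K).
\end{equation}
Taking $\chi=\tilde v-v_n$ and $k=n$, and using~\eqref{eq_clement}, we obtain
\begin{equation}\label{eq_vn}
\|\nabla(v-v_n)\|_{C_K}+n\|v-v_n\|_{C_K}\lesssim M .
\end{equation}
Since $y=\psa(v-v_n)$, this proves~\eqref{eq_F1}.

{\bf Step 4: proof of~\eqref{eq_F2}.}
We have
\[
(\tau,\nabla y)_K=(\tau\cdot\nabla\psa,v-v_n)_K+\sum_i(\chi_i,\partial_i(v-v_n))_{C_K},
\]
where $\chi_i:=d!\,|K|\,\psa\,\tau\cdot\nabla\psi_{\bb_i}$ on $K$ and $\chi_i:=0$ on $C_K\setminus K$. The first term is $\lesssim n^{-1}\|\tau\|_KM$ by~\eqref{eq_vn}. Because of the factor $\psa$, we have $\chi_i\in H^1(C_K)$, and
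\[
\int_{C_K}x_j|\partial_j\chi_i|^2\lesssim\|\tau\|_K^2+\int_K\psi_{\bb_j}\psa^2\,|((\bb_j-\ba)\cdot\nabla)\tau|^2\le\|\tau\|_K^2+[\tau]_K^2 .
\]
Let $k:=\lceil\delta n\rceil\le n$. By~\eqref{eq_cube} and~\eqref{eq_vn},
\[
|(\chi_i-P_k\chi_i,\partial_i(v-v_n))_{C_K}|\lesssim(\delta n)^{-1}(\|\tau\|_K+[\tau]_K)M .
\]
In the remaining term, \eqref{eq_moments} allows us to replace $v_n$ by $\tilde v$. We integrate by parts and use~\eqref{eq_clement} and the inverse inequalities on the cube:
\begin{align*}
|(P_k\chi_i,\partial_i(v-\tilde v))_{C_K}|
&\le\|\partial_iP_k\chi_i\|_{C_K}\|v-\tilde v\|_{C_K}+\|P_k\chi_i\|_{\partial C_K}\|v-\tilde v\|_{\partial C_K}\\
&\lesssim\Big(\frac{k^2}{n^2}+\frac kn\Big)\|\tau\|_KM\lesssim\Big(\delta+\frac1n\Big)\|\tau\|_KM .
\end{align*}
Since $n\approx q$, the three bounds give~\eqref{eq_F2}.
\end{proof}

\subsection{The residual after refinement}

Fix an $hp$-mesh $\CH$, with $\tau$ and $\varphi$ from Lemma~\ref{lem_flux}. For $K\in\CT$ and a simplex $K'\subset K$, we define
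\begin{align*}
\mu(K'):={}&\frac1{p_K^2}\int_{K'}A_K(x;\nabla\tau)\,dx+\frac{h_K^2}{p_K^4}\|\nabla\tau\|_{K'}^2+\frac{h_K}{p_K^2}\|\tau|_K\|_{\partial K'\cap\partial K}^2\\
&+\frac{h_K^2}{p_K^2}\big(\|\varphi\|_{K'}^2+\|f-\Pi_{p_K-1}f\|_{K'}^2\big),
\end{align*}
where the projection is taken on $K$. This quantity is additive under subdivision of $K'$. By~\eqref{eq_inverse} and Lemma~\ref{lem_flux},
\begin{equation}\label{eq_mu}
\sum_{K\in\CT}\mu(K)\lesssim J(\CH).
\end{equation}
Below, primes refer to a second $hp$-mesh $\CH'$.

\begin{lemma}[Indicators after refinement]\label{lem_key}
Let $\CH\le\CH'$ and $0<\delta\le1$. For all $L\in\CT'$, with neighbors taken in $\CT'$,
\[
(\zeta'_L)^2\lesssim\sum_{K'\in\Nb^2(L)}X(K'),
\]
where
\[
X(K'):=\|\D(u_{\CH'}-u_\CH)\|_{K'}^2+\delta^2\|\tau\|_{K'}^2+\delta^{-8}t(K')\mu(K').
\]
\end{lemma}

\begin{proof}
The last term of $\mu$ gives $(\osc'_L)^2\le t(L)\mu(L)$. For the residual norms, it is enough to show that, for every vertex $\bb$ of $\CT'$ and every $z\in Z$,
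\begin{equation}\label{eq_key}
|R_{\CH'}(\psi'_\bb z)|\lesssim\Big(\sum_{K'\in\CT'_\bb}X(K')\Big)^{1/2}\|\nabla z\|_{\omega'_\bb}.
\end{equation}
Indeed, if $\ba$ is a vertex of $L$ and $z\in H^1_0(\omega'_\ba)^m$, then $z$ is the sum of the $\psi'_\bb z$ over the vertices $\bb$ of $\CT'_\ba$.

Let $q:=\min_{K'\in\CT'_\bb}p'_{K'}$, which is comparable to all the degrees of this patch, and let $M:=\|\nabla z\|_{\omega'_\bb}$. We apply Lemma~\ref{lem_fortin} on $\CT'_\bb$ to each component of $z$ and obtain $y=\psi'_\bb z-w$. Since $w\in V(\CH')$,
\[
R_{\CH'}(\psi'_\bb z)=R_{\CH'}(y)=(\varphi,y)-(\tau,\nabla y)-(\D(u_{\CH'}-u_\CH),\D y).
\]
The last term is bounded as required by~\eqref{eq_F1}. So is the first, because
\[
|(\varphi,y)_{K'}|\lesssim\frac{h_{K'}}q\|\varphi\|_{K'}M\lesssim(t(K')\mu(K'))^{1/2}M .
\]
For the middle term, we distinguish two cases.

{\bf Case 1: $q\ge\delta^{-2}$.}
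Then $(\delta q)^{-1}\le\delta$. By Lemma~\ref{lem_sub},
\[
q^{-2}[\tau]_{K'}^2\lesssim q^{-2}\frac{h_{K'}}{h_K}\int_{K'}A_K(x;\nabla\tau)\,dx\lesssim t(K')\mu(K').
\]
Hence~\eqref{eq_F2} gives $|(\tau,\nabla y)_{K'}|\lesssim X(K')^{1/2}M$.

{\bf Case 2: $q<\delta^{-2}$.}
Then $p_K\le p'_{K'}\lesssim\delta^{-2}$ on the patch. We integrate by parts on each $K'\in\CT'_\bb$. The faces of $K'$ that do not lie in $\partial K$ give no net contribution, since $\tau$ is continuous across them and $y\in H^1_0(\omega'_\bb)^m$. By~\eqref{eq_F1} and the trace inequality, $\|y\|_{K'}\lesssim h_{K'}M$ and $\|y\|_{\partial K'}\lesssim h_{K'}^{1/2}M$. Therefore
\[
|(\tau,\nabla y)|^2\lesssim M^2\sum_{K'\in\CT'_\bb}\big(h_{K'}^2\|\nabla\tau\|_{K'}^2+h_{K'}\|\tau|_K\|_{\partial K'\cap\partial K}^2\big).
\]
Each summand is at most $(h_{K'}/h_K)p_K^4\mu(K')=(p_Kp'_{K'})^2t(K')\mu(K')\lesssim\delta^{-8}t(K')\mu(K')$. This proves~\eqref{eq_key}.
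\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm_sat}]
Write $J=J(\CH)$ and $J'=J(\CH')$. We sum Lemma~\ref{lem_key} over $L\in\CT'$ with $\delta=t_0^{1/10}$. By~\eqref{eq_pyth}, \eqref{eq_equiv}, and~\eqref{eq_mu},
\[
J'\le C_0(J-J')+C_0t_0^{1/5}J,
\]
where $C_0\ge1$ does not depend on $t_0$. Choosing $t_0:=(2C_0)^{-5}$ gives the claim with $\gamma_0:=(C_0+\frac12)/(C_0+1)$.
\end{proof}

\section{Proof of Theorem~\ref{thm_lin}}\label{sec_lin}

A single step need not reduce the error. We therefore compare many consecutive steps with one fixed step $\ell$, and we use that the weights~\eqref{eq_t} of the marked elements are summable.

\begin{proof}[Proof of Theorem~\ref{thm_lin}]
Fix $\ell$, and let $\tau$ and $\mu$ be associated with $\CH_\ell$. For $j\ge\ell$, let $t_j$ be the weight~\eqref{eq_t} of the pair $\CH_\ell\le\CH_j$, and let $\Nb_j$ denote neighbors in $\CT_j$.

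{\bf Step 1: one marking step.}
By~\eqref{eq_equiv}, Definition~\ref{def_est}, and~\eqref{eq_bulk}, we have $J_j\lesssim\sum_{L\in\CM_j}\zeta_j(\Nb_j(L))^2$. Lemma~\ref{lem_key} and~\eqref{eq_pyth} then give
\begin{equation}\label{eq_step}
J_j\lesssim(J_\ell-J_j)+\delta^2J_\ell+\delta^{-8}Y_j,\qquad
Y_j:=\sum_{L\in\CM_j}\ \sum_{K'\in\Nb_j^3(L)}t_j(K')\mu(K').
\end{equation}

{\bf Step 2: summability of the $Y_j$.}
Let $K'$ be an element $K\in\CT_\ell$ or one of its descendants. Suppose that a simplex $L$ occurs together with $K'$ in some $Y_j$. Then $h_L\approx h_{K'}$ and $\operatorname{dist}(L,K')\lesssim h_{K'}$. Such simplices belong to boundedly many generations, and those of one generation have disjoint interiors. Their number is therefore bounded, even when all $j\ge\ell$ are taken together.

Fix such an $L$, and let $j_0<j_1<\dots$ be the steps at which the pair $(L,K')$ occurs. A bisected simplex never reappears. Hence the degree of $L$ is multiplied by at least $\Lambda$ between any two of these steps. At each of them, the degrees of $L$ and $K'$ differ by at most a factor $\kappa^3$. Thus
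\[
p^{j_i}_{K'}\ge\kappa^{-3}\Lambda^ip^{j_0}_L\ge\kappa^{-6}\Lambda^ip^\ell_K,
\qquad\text{so that}\qquad
\sum_it_{j_i}(K')\lesssim\frac{h_{K'}}{h_K}.
\]
The descendants of $K$ that lie $k$ generations below it partition $K$ and satisfy $h_{K'}/h_K\lesssim2^{-k/d}$. By the additivity of $\mu$ and~\eqref{eq_mu},
\[
\sum_{j\ge\ell}Y_j\lesssim\sum_{K\in\CT_\ell}\sum_{k\ge0}2^{-k/d}\mu(K)\lesssim J_\ell .
\]

{\bf Step 3: averaging.}
We average~\eqref{eq_step} over $\ell\le j<\ell+n$. Since $J_j\ge J_{\ell+n}$,
\[
J_{\ell+n}\le C_1(J_\ell-J_{\ell+n})+C_1\big(\delta^2+\delta^{-8}n^{-1}\big)J_\ell,
\]
with $C_1$ independent of $\ell$, $n$, and $\delta$. We fix first $\delta$ and then $n=n_0$ so that $C_1(\delta^2+\delta^{-8}n_0^{-1})\le\frac12$. Then
\[
J_{\ell+n_0}\le\frac{C_1+1/2}{C_1+1}J_\ell\qquad\forall\ell\ge0 .
\]
The theorem follows by iteration and by the monotonicity of $J_\ell$.
\end{proof}

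\section{Proof of Theorem~\ref{thm_opt}}\label{sec_opt}

In this section, all meshes belong to $\TT$ and carry the same uniform degree $p$.

\subsection{Local best errors}

For a simplex $K$ and a set $\CA$ of simplices, let
\begin{equation}\label{eq_e}
e(K):=\min_{v\in V_p(K)}\|\D(u-v)\|_K^2+\osc_K^2,\qquad E(\CA):=\sum_{K\in\CA}e(K).
\end{equation}
The value $e(K)$ does not depend on the mesh that contains $K$, and $E$ does not increase under refinement. The equivalence of local and global best errors is due to Veeser~\cite{Vee16} for fixed $p$, and $p$-robust versions are given in~\cite{Voh,DemV}. We need it in the following form, which Appendix~\ref{app} derives from Proposition~\ref{prop_min}.

\begin{lemma}[Localization]\label{lem_loc}
For $\CT\in\TT$, there are $v_p\in V(\CT,p)$ and $z_\ba\in H^1_0(\oma)^m$ such that
\[
\D u=\D v_p+\sum_\ba\D z_\ba,\qquad\|\nabla z_\ba\|^2\lesssim E(\Nb(\CTa)).
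\]
\end{lemma}

The next lemma is a version of Stevenson's argument~\cite{Ste07}. A $p$-independent threshold for the Poisson problem with polynomial source was obtained in~\cite{CDGV}.

\begin{lemma}[Number of marked elements]\label{lem_mark}
We have $J(\CT,p)\approx E(\CT)$. Moreover, there are $\theta_\star,c_0\in(0,1)$, depending only on $\CT_0$ and $C_\eta$, with the following property. If $\theta\le\theta_\star$ and $\CS\in\TT$ satisfies $E(\CS)\le c_0E(\CT)$, then a set $\CM\subset\CT$ of minimal cardinality satisfying~\eqref{eq_bulk} has
\[
\#\CM\lesssim\#(\CS\vee\CT)-\#\CT .
\]
\end{lemma}

\begin{proof}
Let $\CH=(\CT,p)$ and $J=J(\CH)$. Clearly $E(\CT)\le J$. By Galerkin orthogonality and Lemma~\ref{lem_loc},
\[
\|\D(u-u_\CH)\|^2=\sum_\ba R_\CH(z_\ba)\lesssim\sum_\ba r_\ba E(\Nb(\CTa))^{1/2}.
\]
Let $\CA\subset\CT$. We split this sum according to whether $\Nb(\CTa)$ contains an element of $\CA$. If it does, then $\ba$ is a vertex of an element of $\Nb(\CA)$. We also have $\osc(\CT)\le\zeta(\CA)+E(\CT\setminus\CA)^{1/2}$. The Cauchy--Schwarz inequality and~\eqref{eq_equiv} yield
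\[
J\lesssim J^{1/2}\big(\zeta(\Nb(\CA))+E(\CT\setminus\CA)^{1/2}\big).
\]
For $\CA=\emptyset$, this gives $J\lesssim E(\CT)$. In general, it gives
\[
\eta(\CT)^2\le C_2\big(\eta(\Nb^2(\CA))^2+E(\CT\setminus\CA)\big)
\]
with $C_2\ge1$. Take $\CA:=\CT\setminus(\CS\vee\CT)$. Then $E(\CT\setminus\CA)\le E(\CS\vee\CT)\le c_0E(\CT)$. Since $E(\CT)\lesssim\eta(\CT)^2$, we can fix $c_0$ such that $C_2c_0E(\CT)\le\eta(\CT)^2/2$. Then $\Nb^2(\CA)$ satisfies~\eqref{eq_bulk} for $\theta\le\theta_\star:=1/(2C_2)$. Hence $\#\CM\lesssim\#\CA\le\#(\CS\vee\CT)-\#\CT$.
\end{proof}

\subsection{Choice of the comparison meshes}

As in~\cite{DKS16}, we also use the finest common coarsening $\CS\wedge\CT$, in which a simplex is bisected if it is bisected in both $\CS$ and $\CT$. Each of its elements belongs to one of the two meshes and is a union of elements of the other.

This partition is conforming. Indeed, let $K\in\CS$ and $K'\in\CT$ be two of its elements. Since $K'$ is a union of elements of $\CS$, the set $K\cap K'$ is a union of subsimplices of $K$. Being convex, it is empty or a single subsimplex of $K$. The same holds for $K'$ by symmetry. Thus $\CS\wedge\CT\in\TT$, and
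\begin{equation}\label{eq_lattice}
\#(\CS\vee\CT)-\#\CT=\#\CS-\#(\CS\wedge\CT),\qquad E(\CS\wedge\CT)\le E(\CS)+E(\CT).
\end{equation}
We choose the comparison meshes on a lower convex envelope, a device familiar from optimal tree pruning~\cite{CLG89}.

\begin{proof}[Proof of Theorem~\ref{thm_opt}]
Let $\mathbb S$ be the finite set of meshes of $\TT$ of which $\CS$ is a refinement, including $\CS$ itself. Write $|\CS'|:=\#\CS'-\#\CT_0$. Consider the convex hull of the quadrants $[E(\CS'),\infty)\times[|\CS'|,\infty)$ for $\CS'\in\mathbb S$. Its lower boundary is the graph of a convex, nonincreasing, piecewise affine function
\[
\Phi:[E(\CS),\infty)\to[0,|\CS|].
\]
The left end of each affine piece is a point $(E(\CS'),|\CS'|)$ with $\CS'\in\mathbb S$.

Let $k\le j\le\ell$. If $J_j=0$, then $\CM_j=\emptyset$, so we assume that $\epsilon_j:=c_0E(\CT_j)>0$. For $c$ small enough, the hypothesis and Lemma~\ref{lem_mark} give $E(\CS)\le\epsilon_j/2$. Let $-s_j\le0$ be the right derivative of $\Phi$ at $\epsilon_j$, and let $\CS_j\in\mathbb S$ correspond to the left end of that affine piece. Then $E(\CS_j)\le\epsilon_j$, and $\CS_j$ minimizes $|\CS'|+s_jE(\CS')$ over $\mathbb S$. We compare it with $\CS_j\wedge\CT_j\in\mathbb S$. By Lemma~\ref{lem_mark} and~\eqref{eq_lattice},
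\[
\#\CM_j\lesssim|\CS_j|-|\CS_j\wedge\CT_j|\le s_j\big(E(\CS_j\wedge\CT_j)-E(\CS_j)\big)\le s_jE(\CT_j).
\]
By convexity, $|\Phi'|\ge s_j$ on $(\epsilon_j/2,\epsilon_j)$. Hence
\[
\#\CM_j\lesssim\int_{\epsilon_j/2}^{\epsilon_j}|\Phi'| .
\]
Theorem~\ref{thm_lin} gives $\epsilon_{j+n}\lesssim\gamma^n\epsilon_j$ for $j+n\le\ell$, so these intervals have bounded overlap. Therefore $\sum_{j=k}^\ell\#\CM_j\lesssim\Phi(E(\CS))\le|\CS|$. The last assertion of the theorem follows from~\eqref{eq_closure}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem_loc}}\label{app}

Multiplication by $\psa$ raises the degree by one. We first use it to build a conforming approximation of degree $p+1$. We then return to degree $p$ with the operators
\[
L_\ba z:=\psa\Big(z+\frac1p\big((\ba-x)\cdot\nabla\big)z\Big),
\]
which act elementwise and componentwise.

{\bf Step 1: properties of $L_\ba$.}
Since $\sum_\ba\psa(\ba-x)=0$, we have $\sum_\ba L_\ba z=z$. By Euler's identity, the terms of degree $p$ in the bracket cancel when $z\in\CP_p$. Hence $L_\ba$ maps $\CP_p(\CT)$ into $\CP_p(\CTa)$. The function $L_\ba z$ vanishes on the faces opposite to $\ba$. On a face containing $\ba$, the field $\ba-x$ is tangential, so the trace of $L_\ba z$ depends only on that of $z$. Thus $L_\ba$ maps piecewise polynomials in $H^1_0(\Omega)$ into $H^1_0(\oma)$, and those in $H_0(\ddiv,\Omega)$ into $H_0(\ddiv,\oma)$.

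On $K\in\CTa$, we have $\psa(\ba-x)=\sum_\bb\psa\psi_\bb(\ba-\bb)$, so that $|\psa(\ba-x)\cdot\xi|^2\le A_K(x;\xi)$. The gradient of $\psa(\ba-x)$ is uniformly bounded. Applying~\eqref{eq_inverse} to $z\in\CP_{p+1}(K)$ and to its derivatives, we obtain
\begin{equation}\label{eq_L}
\|L_\ba z\|_K\lesssim\|z\|_K,\qquad\|\nabla L_\ba z\|_K\lesssim\|\nabla z\|_K+h_K^{-1}\|z\|_K .
\end{equation}
If $z\in\CP_{p+1}(K)^3$ is divergence-free, then so is $((\ba-x)\cdot\nabla)z$. In this case, \eqref{eq_inverse} gives
\begin{equation}\label{eq_Ldiv}
\|\ddiv L_\ba z\|_K=\Big\|\nabla\psa\cdot\Big(z+\frac1p((\ba-x)\cdot\nabla)z\Big)\Big\|_K\lesssim\frac p{h_K}\|z\|_K .
\end{equation}

{\bf Step 2: the case $\D=\nabla$.}
Let $w\in\CP_p(\CT)$ realize the minima in~\eqref{eq_e} and have the same elementwise means as $u$. By Proposition~\ref{prop_min}(i) and the Poincar\'e inequality, there is $s_\ba\in\CP_{p+1}(\CTa)\cap H^1_0(\oma)$ with
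\[
\|\nabla(s_\ba-\psa w)\|_{\oma}^2\lesssim\|\nabla(\psa(u-w))\|_{\oma}^2\lesssim E(\CTa).
\]
Let $s:=\sum_\ba s_\ba$. The function $s_\ba-\psa w$ vanishes on one face of each $K\in\CTa$. The Friedrichs inequality therefore gives
\[
h_K^{-2}\|s-w\|_K^2+\|\nabla(s-w)\|_K^2\lesssim E(\Nb(K)).
\]
We apply Proposition~\ref{prop_min}(i) again, now with degree $p$, to $L_\ba w$ and $L_\ba s$. By~\eqref{eq_L}, we obtain $s'_\ba\in\CP_p(\CTa)\cap H^1_0(\oma)$ with
\[
\|\nabla(s'_\ba-L_\ba w)\|_{\oma}^2\lesssim\|\nabla L_\ba(s-w)\|_{\oma}^2\lesssim E(\Nb(\CTa)).
\]
The functions $v_p:=\sum_\ba s'_\ba$ and $z_\ba:=(\psa u-s_\ba)+(L_\ba s-s'_\ba)$ have the required properties.

{\bf Step 3: the case $\D=\curl$.}
Let $B:=\curl u\in H_0(\ddiv,\Omega)$. Let $w$ be its elementwise $L^2$ projection onto $\curl\ND_p(K)$, which is the space of divergence-free fields in $\CP_p(K)^3$. In particular, $B-w$ has zero elementwise means.

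For a function $r$ with zero elementwise means, let $\mathcal Br$ be, on each $K$, the field of least norm in $H_0(\ddiv,K)$ with divergence $r$. The operator $\mathcal B$ is linear. By duality and~\eqref{eq_jackson}, $\|\mathcal Br\|_K\le h_K\|r\|_K$, and $\|\mathcal Br\|_K\le(h_K/p)\|r\|_K$ if $\Pi_pr=0$.

The fields
\[
c_\ba:=\psa B-\mathcal B\big(\nabla\psa\cdot(B-w)\big)\in H_0(\ddiv,\oma)
\]
sum to $B$. They satisfy $\ddiv c_\ba=\nabla\psa\cdot w$ and $\|c_\ba-\psa w\|_{\oma}^2\lesssim E(\CTa)$. Proposition~\ref{prop_min}(ii) gives $s_\ba\in\RT_{p+1}(\CTa)\cap H_0(\ddiv,\oma)$ with the same divergence and the same bound. The sum $s:=\sum_\ba s_\ba$ is divergence-free, so it belongs to $\CP_{p+1}(\CT)^3$. Moreover, $\|s-w\|_K^2\lesssim E(\Nb(K))$.

Next, the fields
\[
c'_\ba:=L_\ba s-\mathcal B\big((I-\Pi_p)\ddiv L_\ba s\big)\in H_0(\ddiv,\oma)
\]
sum to $s$ and have divergence in $\CP_p(\CTa)$. Since $(I-\Pi_p)\ddiv L_\ba w=0$, the estimates~\eqref{eq_L} and~\eqref{eq_Ldiv} with $z=s-w$ give
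\[
\|c'_\ba-L_\ba w\|_{\oma}^2\lesssim\|s-w\|_{\oma}^2\lesssim E(\Nb(\CTa)).
\]
Proposition~\ref{prop_min}(ii) gives $s'_\ba\in\RT_p(\CTa)\cap H_0(\ddiv,\oma)$ with the same divergence as $c'_\ba$ and the same bound. The sum of the $s'_\ba$ is divergence-free. By discrete exactness~\cite{AFW06}, it equals $\curl v_p$ for some $v_p\in V(\CT,p)$.

Finally, the fields $y_\ba:=(c_\ba-s_\ba)+(c'_\ba-s'_\ba)\in H_0(\ddiv,\oma)$ are divergence-free. They sum to $B-\curl v_p$ and satisfy $\|y_\ba\|^2\lesssim E(\Nb(\CTa))$. Proposition~\ref{prop_pot} on $\oma$ gives $y_\ba=\curl z_\ba$. Its constant is uniform, since the patches of the meshes of $\TT$ have finitely many shapes up to translation and dilation. \qed

\end{document}
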